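\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}\newcommand{\M}{\mathbb{M}}
\newcommand{\Oh}{\mathcal{O}}\newcommand{\Eh}{\mathcal{E}}\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Rh}{\mathcal{R}}\newcommand{\Th}{\mathcal{T}}
\newcommand{\eo}{\mathfrak{o}}\newcommand{\eB}{\mathfrak{B}}\newcommand{\eX}{\mathfrak{X}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Ptt}{\mathrm{Pic}^{\mathrm{tt}}}
\newcommand{\red}{\mathrm{red}}\newcommand{\sn}{\mathrm{sn}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\oK}{\overline{K}}\newcommand{\oY}{\overline{Y}}
\newcommand{\silo}{\stackrel{\sim}{\longrightarrow}}
\newtheorem{theorem}{Theorem}
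\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\hspace*{\fill}$\Box$\par\medskip}
\begin{document}
\title{Vector bundles and $p$-adic representations\\ on singular and open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Consider a smooth proper variety $X$ over a finite extension $K$ of $\Q_p$ whose $H^1$ has good reduction. In \cite{DW1}, Theorem 20, Deninger and Werner construct an isomorphism of topological groups
\begin{equation}\label{eq:1}
\alpha^{\tau}:\Pic^{\tau}_X(\C_p)\silo Ch(\pi_1^{\mathrm{ab}}(X))\;.
\end{equation}
Its target is the closure of the group of smooth characters, i.e.\ of the continuous characters of the geometric fundamental group which are fixed by an open subgroup of $G_K=\mathrm{Gal}(\oK/K)$. Thus the Galois action alone decides which characters come from line bundles.

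We show that this principle holds in every rank and on every variety. Let $X_K$ be a separated scheme of finite type over $K$, or a proper rigid space over $K$. It may be singular, reducible or non-reduced, and nothing is assumed about its reduction. Suppose that $X=X_K\otimes\C_p$ is connected and, enlarging $K$, fix $x\in X_K(K)$. A continuous representation
\[
\rho:\pi_1(X,x)\longrightarrow\GL_r(\C_p)
\]
defines a vector bundle $V_\rho$ for the $v$-topology of $X$. We call $\rho$ associated with an ordinary vector bundle $E$ on $X$ if $V_\rho$ comes from $E$. Our main result, Theorem \ref{main}, is the equivalence of the following conditions.
\begin{itemize}
\item[(a)] $\rho$ is a uniform limit of representations with open stabilizer in $G_K$.
\item[(b)] $\rho$ is associated with a vector bundle on $X$.
\item[(c)] $\rho$ is associated with a vector bundle on $X$ which carries a stratification, and hence an integrable connection.
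\item[(d)] The Higgs field of $V_\rho$ vanishes on the smooth locus of $X_\red$.
\end{itemize}
If $X$ is a scheme, proper or not, the bundles in (b) and (c) are algebraic. If $X$ is proper and seminormal, we obtain a bijection generalizing (\ref{eq:1}) to all ranks.

The main point is that (d) yields a bundle on the singular space $X$ itself. For arbitrary $v$-bundles this fails already on a normal surface. For representations we prove it in section 3. We lift $\rho$ to $B^+_{dR}/t^3$, use the lifting to construct compatible integrable connections on all smooth spaces over $X$, and show that such a system descends to $X$. Section 4 brings in the Galois action. It relies on section 2, where we prove that (d) is a closed condition which forces finite monodromy at infinity.

In section 5 we return to line bundles on a proper scheme $X$. If $\mathbb{G}_a^u\times\mathbb{G}_m^d$ is the affine part of $\Pic^0_X$, then (\ref{eq:1}) has to be replaced by the exact sequences
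\[
0\to\C_p^u\to\Ptt(X)\xrightarrow{\alpha}Ch(\pi_1^{\mathrm{ab}}(X))\to0\;,\quad
0\to\Ptt(X)\to\Pic^\tau(X)\to\Q^d\to0\;.
\]
Here $\Ptt(X)$ is the group of topologically torsion line bundles. In particular (\ref{eq:1}) holds for all normal proper varieties.

Let us describe the relation to earlier work. For smooth proper rigid spaces of arbitrary reduction, Heuer \cite{He1}, \cite{He2} identified $\Ptt(X)$ with the group of characters satisfying (d). For curves, Deninger and Kamlesh \cite{DK} deduce the vanishing of the Higgs field from Galois invariance of the representation. Representations were attached to bundles of higher rank in \cite{DW2}, \cite{DW3} and \cite{Wu}. The $p$-adic Simpson correspondence is due to Faltings \cite{Fa} for curves and to Heuer \cite{He3} for smooth proper spaces. On singular spaces, Guo's Hodge--Tate decomposition \cite{Gu} and the correspondence of Cai and Liu \cite{CL} are formulated on the \'eh-site, whose vector bundles need not come from $X$. For $r\ge2$ we do not attempt a numerical description of the bundles occurring in (b), and we compare analytic structures only for $r=1$.

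\section{Vector bundles associated with representations}

We write $C=\C_p$, denote its ring of integers by $\eo$ and put $\eo_n=\eo/p^n\eo$. A {\em space} is a separated scheme of finite type over $C$ or a rigid space over $C$. Vector bundles on schemes are algebraic. Reduced spaces have resolutions of singularities, given in the quasi-compact case by finitely many blow-ups in nowhere dense centres \cite{Te}.

By $X_v$ we denote the $v$-site \cite{Sch3} of $X$, respectively of its analytification, with its sheaves $\Oh^+\subset\Oh$. Proper surjections are $v$-coverings. A {\em $v$-bundle} $V$ is a locally free $\Oh$-module of finite rank on $X_v$. A {\em lattice} in $V$ is a locally free $\Oh^+$-submodule $V^+$ with $V^+[1/p]=V$. On a quasi-compact rigid space any two lattices are commensurable.

A vector bundle $E$ defines a $v$-bundle $E_v$. We call $V$ {\em analytic} if it comes from a rigid analytic vector bundle. The seminormalization $X^\sn$ of $X_\red$ has the same $v$-site as $X$. On a seminormal rigid space the functor $E\mapsto E_v$ is fully faithful (\cite{KL}, Theorem 8.2.3; see also \cite{SW}, Proposition 10.2.3).

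A {\em local system} on $X$ is a system $\Lambda=(\Lambda_n)$ of \'etale sheaves of $\eo_n$-modules with $\Lambda_{n+1}/p^n=\Lambda_n$, such that $\Lambda_n$ becomes isomorphic to $\eo_n^r$ on a finite \'etale covering. We put
\[
V^+(\Lambda)=\varprojlim\Lambda_n\otimes_{\eo_n}\Oh^+/p^n\;,\qquad V(\Lambda)=V^+(\Lambda)[1/p]\;.
\]
Let $X$ be connected, $x\in X(C)$ and $\pi=\pi_1(X,x)$. We give $\Hom_c(\pi,\GL_r(C))$ the topology of uniform convergence. Every $\rho$ in this set stabilizes a free $\eo$-lattice in $C^r$ and hence gives a local system $\Lambda$. The $v$-bundle $V_\rho=V(\Lambda)$ depends only on $\rho$. It is obtained by descending $\Oh^r$ along the limit $\tilde X\to X$ of all pointed connected finite \'etale coverings, and its fibre at $x$ is $C^r$.

\begin{defn}
A vector bundle $E$ on $X$ and a representation $\rho$ are associated if $E_v\cong V_\rho$. We denote by $\eB_X$ the category of vector bundles which are associated with some representation.
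\end{defn}

The next two statements are in essence known, cf.\ \cite{Fa}, \cite{Wu}, \cite{He1}.

\begin{lemma}\label{basis}
Let $S$ be a diamond over $C$ such that $p$ annihilates $H^1(S_v,\Oh^+/p^2)$. Let $V^+$ be a lattice on $S$ and $e$ a basis of $V^+/p^n$, where $n\ge2$. Then $V^+$ has a basis congruent to $e$ modulo $p^{n-1}$.
\end{lemma}

\begin{proof}
The obstruction to lifting a vector $e_i$ to $V^+/p^{n+2}$ lies in $H^1$ of $p^nV^+/p^{n+2}V^+$. Its image in $H^1$ of $p^{n-1}V^+/p^{n+1}V^+$ is the obstruction to lifting $e_i\bmod p^{n-1}$ to $V^+/p^{n+1}$. Both sheaves are isomorphic to $(\Oh^+/p^2)^r$, and the map between them is multiplication by $p$. Hence $V^+/p^{n+1}$ has a basis congruent to $e$ modulo $p^{n-1}$. Now iterate and pass to the limit.
\end{proof}

\begin{prop}\label{proper}
Let $X$ be a proper space.\\
i) The functor $\Lambda\mapsto V^+(\Lambda)$ is fully faithful, and
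\[
\Hom(V(\Lambda),V(\Lambda'))=\Hom(\Lambda,\Lambda')[1/p]\;.
\]
ii) Let $V^+$ be a lattice and $\iota:V^+/p^n\silo V^+(\Lambda)/p^n$ an isomorphism, $n\ge2$. Then $V^+=V^+(\Lambda')$ for a local system $\Lambda'$, and $\iota\bmod p^{n-1}$ is induced by an isomorphism $\Lambda'_{n-1}\cong\Lambda_{n-1}$.
\end{prop}

\begin{proof}
We may assume that $X$ is connected. For every proper rigid space $X'$ the groups $H^i(X'_\et,\Z/p^n)$ are finite, and
\begin{equation}\label{eq:2}
H^i(X'_\et,\Z/p^n)\otimes\eo_n\longrightarrow H^i(X'_v,\Oh^+/p^n)
\end{equation}
is an almost isomorphism (\cite{Sch2}, Theorem 3.17). Pass to the limit over the pointed connected finite \'etale coverings $X'$ of $X$. We find that $H^1(\tilde X_v,\Oh^+/p^n)$ is almost zero and that $\Oh(\tilde X)=C$, whence $\Oh^+(\tilde X)=\eo$. Thus $V^+(\Lambda)(\tilde X)$ is the representation corresponding to $\Lambda$, which proves i).

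On $\tilde X$, a basis of $\Lambda$ gives a basis $e$ of $V^+/p^n$. By Lemma \ref{basis} there is a basis $e'$ of $V^+$ on $\tilde X$ with $e'\equiv e\bmod p^{n-1}$. In this basis the descent datum of $V^+$ is a continuous homomorphism $\pi\to\GL_r(\eo)$, congruent modulo $p^{n-1}$ to the one defining $\Lambda$. This proves ii).
\end{proof}

Let $Y$ be a smooth rigid space and $\nu:Y_v\to Y_\et$ the projection. Every $v$-bundle $V$ on $Y$ has a canonical Higgs field $\theta_V:V\to V\otimes\Omega^1_Y(-1)$ with the following properties (\cite{RC}, Theorem 1.0.3 and \cite{He3}, \S\,4).
\begin{itemize}
\item[(H1)] It is functorial in $V$ and $Y$, and compatible with conjugation by continuous automorphisms of $C$.
\item[(H2)] It vanishes if and only if $V$ is analytic. Then $V=(\nu_*V)_v$.
\item[(H3)] \'Etale locally on $Y$ there is an analytic Higgs bundle which becomes isomorphic to $(V,\theta_V)$ on a $v$-covering.
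\end{itemize}
By (H3) the points where $\theta_V$ vanishes form a closed analytic subset. If $Y$ is connected and this subset has an interior point, then $\theta_V=0$.

We say that a $v$-bundle $V$ on an arbitrary space $X$ {\em has no Higgs field} if $\theta_V$ vanishes on the smooth locus of $X_\red$. We use the same words for $\rho$ or $\Lambda$ if $V=V_\rho=V(\Lambda)$.

\begin{lemma}\label{pull}
If $V$ has no Higgs field, then $f^*V$ is analytic for every morphism $f:Y\to X$ from a smooth rigid space.
\end{lemma}

\begin{proof}
The Higgs field vanishes on a resolution $Y_0$ of $X_\red$, because it vanishes on a dense Zariski open subset. Let $Y$ be connected. A resolution of $(Y\times_XY_0)_\red$ is proper and surjective over $Y$. It is smooth over a dense Zariski open subset by \cite{BH}, Theorem 1.1, and so has a section over some non-empty open $U\subset Y$. Then $f|_U$ factors over $Y_0$. Hence $\theta_{f^*V}$ vanishes on $U$, and therefore on $Y$.
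\end{proof}

To control limits we compute on the circle $\T=\mathrm{Sp}\,R$, where $R=C\langle z^{\pm1}\rangle$. Let $\T_\infty\to\T$ be the perfectoid $\Z_p(1)$-covering with algebra $R_\infty=C\langle z^{\pm1/p^\infty}\rangle$, and let $\gamma$ generate $\Z_p(1)$. We use Gauss norms and write $R^+$ for the unit ball of $R$. Every $v\in R_\infty$ has a unique expansion
\[
v=\sum_az^av_a\;,\qquad a\in\Z[1/p]\cap[0,1)\;,\quad v_a\in R\;,
\]
and $\|v\|=\max\|v_a\|$. We have $\gamma z^a=\zeta_az^a$ with $|\zeta_a-1|\ge|p|$ for $a\ne0$. Given a lattice $V^+$ on $\T$, call a basis of $V^+$ over $\T_\infty$ {\em adapted} if the matrix $U$ of $\gamma$ lies in $1+p^3M_r(R^+)$.

\begin{lemma}\label{circle}
i) If $V^+/p^4$ is trivial on $\T$, there is an adapted basis.\\
ii) Assume that for every $n$ there is a lattice $V_n^+$ in an analytic $v$-bundle $V_n$ on $\T$ with $V_n^+/p^n\cong V^+/p^n$. Then $U=1$ for every adapted basis of $V^+$.
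\end{lemma}

\begin{proof}
Lemma \ref{basis} applies to the affinoid perfectoid space $\T_\infty$.\\[0.2cm]
i) This is the usual decompletion argument, cf.\ \cite{Fa}. By Lemma \ref{basis} there is a basis with $U\equiv1\bmod p^3$. Let $U_0$ be the component of $U$ with $a=0$, and suppose that $U\equiv U_0\bmod p^m$, $m\ge3$. Write $U-U_0=W-\gamma W$ with $W\equiv0\bmod p^{m-1}$. Changing the basis by $1+W$ replaces $U$ by
\[
(1+W)^{-1}U(1+\gamma W)\equiv U-W+\gamma W=U_0\bmod p^{m+1}\;.
\]
The successive changes of basis converge.\\[0.2cm]
ii) Let $n\ge3$. By Lemma \ref{basis}, $V_n^+$ has a basis over $\T_\infty$ in which $\gamma$ acts by a matrix $U_n\equiv U\bmod p^{n-1}$. Since $V_n$ is analytic,
\[
N=V_n(\T)=\{v\in R_\infty^r\mid U_n\gamma(v)=v\}
\]
is a projective $R$-module of rank $r$. For $v\in N$ we have $\|U\gamma(v)-v\|\le|p|^{n-1}\|v\|$, that is
\[
\|(\zeta_aU-1)v_a\|\le|p|^{n-1}\|v\|\quad\mbox{for all }a\;.
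\]
For $a\ne0$ this gives $\|v_a\|\le|p|^{n-2}\|v\|$. Hence $\|v_0\|=\|v\|$, and the $R$-linear map $N\to R^r$, $v\mapsto v_0$, is injective. So every $w\in R^r$ has a multiple $fw$ in its image, with $0\ne f\in R$. As the Gauss norm is multiplicative, the inequality for $a=0$ gives $\|(U-1)w\|\le|p|^{n-1}\|w\|$. Now let $n$ tend to infinity.
\end{proof}

\begin{prop}\label{closed}
i) For a connected space $X$, the representations without Higgs field form a closed subset of $\Hom_c(\pi,\GL_r(C))$.\\
ii) Let $Y$ be the complement of a normal crossings divisor in a smooth proper variety $\oY$. Let $\Lambda$ be a local system on $Y$ without Higgs field such that $\Lambda_4$ is constant. Then $\Lambda$ extends to a local system on $\oY$ without Higgs field.
\end{prop}

\begin{proof}
i) Let $\rho$ be the limit of representations $\rho_n$ without Higgs field. After a conjugation we may assume that all of them have values in $\GL_r(\eo)$ and that $\rho_n\equiv\rho\bmod p^n$. A smooth $C$-point of $X_\red$ lies in a polydisc $D$ on which the local system of $\rho\bmod p^4$ is constant. By Lemma \ref{circle}, $g^*V_\rho$ is trivial for every $g:\T\to D$. Every tangent direction of $D$ is attained by such a map $g$. By (H1) the Higgs field vanishes on $D$.\\[0.2cm]
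ii) Choose a smooth point of the boundary, a local equation $z$ of the boundary and a transversal disc with coordinate $z$. The inertia group at this point acts through a homomorphism $\rho_0:\Z_p(1)\to1+p^4M_r(\eo)$. Let $\Lambda^0$ be the local system on $\T$ defined by $\rho_0$ and $\T_\infty\to\T$. Then $V^+(\Lambda^0)$ has an adapted basis with $U=\rho_0(\gamma)^{\pm1}$.

Fix $n$. By Abhyankar's lemma, a covering which trivializes $\Lambda_n$ is a disjoint union of Kummer coverings over a sufficiently small punctured disc. Hence, for small $\varepsilon\in C^*$, the pullback of $\Lambda_n$ to $\T$ under $z\mapsto\varepsilon z$ is isomorphic to $\Lambda^0_n$. The pullback of $V(\Lambda)$ is analytic. Thus Lemma \ref{circle} ii) applies to $V^+(\Lambda^0)$ and shows that $\rho_0$ is trivial. By purity of the branch locus $\Lambda$ extends to $\oY$. The Higgs field of the extension vanishes on $Y$, hence everywhere.
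\end{proof}

\section{Connections and descent to singular spaces}

Put $B=B^+_{dR}/t^3=(A_{\inf}/\xi^3)[1/p]$. This is an Artinian local Banach algebra over $\Q_p$ with residue field $C$. There is no continuous ring section $C\to B$, but the following substitute suffices.

\begin{lemma}\label{lift}
Let $H\subset\GL_r(\eo)$ be a compact, topologically finitely generated subgroup. Then the inclusion lifts to a continuous homomorphism $H\to\GL_r(B)$.
\end{lemma}

\begin{proof}
Let $\Delta\subset H$ be a dense subgroup with finitely many generators $h_i$. The subgroup $\Delta_1=\Delta\cap(1+pM_r(\eo))$ has finite index, so it has finitely many generators $u_j$. Let $A_0\subset\eo$ be the image of the map $\Z_p\langle T_1,\ldots,T_m\rangle\to\eo$ which sends the variables to the entries of the matrices $h_i^{\pm1}$ and $(u_j-1)/p$. We give $A_0$ its own $p$-adic topology, for which it is complete.

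We have $\Delta\subset\GL_r(A_0)$ and $\Delta_1\subset1+pM_r(A_0)$. The image of $\Delta_1$ in $\GL_r(A_0/p^n)$ is finitely generated, nilpotent and of finite exponent, hence finite. So the closure of $\Delta$ in $\GL_r(A_0)$ is compact. It maps continuously and bijectively onto $H$. Therefore $H\subset\GL_r(A_0)$, and this inclusion is continuous.

It remains to lift the inclusion of the affinoid domain $A=A_0[1/p]$ into $C$ to a continuous homomorphism $A\to B$. Choose a Noether normalization $A'=\Q_p\langle z_1,\ldots,z_l\rangle\subset A$. Lifting the $z_i\in\eo$ to $A_{\inf}/\xi^3$ gives a continuous lifting $A'\to B$. Non-zero elements of $A'$ are non-zero in $C$ and so become units in $B$. Thus the lifting extends to the quotient field of $A'$. It extends further to the quotient field of $A$, which is a finite separable extension. The resulting map $A\to B$ is continuous, because it is $A'$-linear and $A$ is finite over $A'$.
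\end{proof}

Let $\B=\B^+_{dR}/t^3$ be the corresponding period sheaf on the $v$-site. We have $t^i\B/t^{i+1}\B=\Oh(i)$ for $i\le2$. Connections were attached to $\B^+_{dR}$-local systems in \cite{Sch1}, \S\,7. The following construction uses Bockstein operators, like the de Rham comparison in \cite{BMS}. It needs no model of $Y$ over $K$.

\begin{prop}\label{conn}
Let $Y$ be a smooth rigid space and $\M$ a locally free $\B$-module on $Y_v$ with $\M/t\M=E_v$ for a vector bundle $E$. Then $E$ carries an integrable connection, functorially in $\M$ and $Y$.
\end{prop}

\begin{proof}
There is an isomorphism of graded algebras $\bigoplus\Omega^i_Y\cong\bigoplus R^i\nu_*\Oh(i)$ which sends $du/u$ to the Kummer class of the unit $u$ (\cite{Sch2}, Proposition 3.23 and Lemma 3.24). Hence $R^i\nu_*(t^i\M/t^{i+1}\M)=E\otimes\Omega^i_Y$ for $i\le2$. The boundary maps for the $t$-adic filtration of $\M$ give
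\[
E\xrightarrow{\ \beta\ }E\otimes\Omega^1_Y\xrightarrow{\ \beta\ }E\otimes\Omega^2_Y\;.
\]
These are consecutive differentials on the first page of the spectral sequence of the filtration, so $\beta^2=0$. They satisfy the Leibniz rule with respect to the corresponding maps for $\B$.

For $\M=\B$ we claim that $\beta=d$. A unit $u$ lifts $v$-locally to the Teichm\"uller element $[u^\flat]$, where $u^\flat$ is a system of $p$-power roots of $u$. Changing $u^\flat$ by an element of $\Z_p(1)=\Z_pt$, say $ct$, multiplies $[u^\flat]$ by $1+ct$ modulo $t^2$. Thus $\beta(u)/u$ is the Kummer class of $u$, and $\beta(u)=du$. Every function is locally a sum of two units, so $\beta=d$ on $\Oh_Y$. The Leibniz rule and $\beta^2=0$ then give $\beta(f\,dg)=df\wedge dg$.

For general $\M$, it follows that the first map $\beta$ is a connection and the second one is its extension to $1$-forms. The curvature is $\beta^2=0$. Functoriality follows from that of boundary maps and Kummer classes.
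\end{proof}

Connections allow us to extend bundles to infinitesimal neighbourhoods. This is what is needed for descent along a blow-up, by the following standard consequence of the theorem on formal functions.

\begin{lemma}\label{glue}
Let $T$ be a quasi-compact space and $f:\tilde T\to T$ the blow-up of a coherent ideal $I$. Put $Z_n=V(I^n)$ and $D_n=f^{-1}Z_n$. For all large $n$, vector bundles on $T$ are equivalent to triples consisting of a bundle on $\tilde T$, a bundle on $Z_n$ and an isomorphism of their pullbacks to $D_n$.
\end{lemma}

\begin{proof}
The assertion is local on $T$. By relative GAGA over affinoids it suffices to treat the spectrum of a noetherian ring. The ideal $J=I\Oh_{\tilde T}$ is relatively ample. Take $n\ge1$ so large that $f_*J^m=I^m$ and $R^if_*J^m=0$ for all $m\ge n$ and $i>0$. Then
\[
\Oh_T=f_*\Oh_{\tilde T}\times_{f_*\Oh_{D_n}}\Oh_{Z_n}\;,
\]
which gives full faithfulness.

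It remains to see that every triple is locally trivial on $T$. This is clear outside $V(I)$, so let $T$ be local with closed point in $V(I)$. A basis of the bundle on $Z_n$ trivializes the bundle $F$ on $\tilde T$ along $D_n$. Hence $H^1(\tilde T,F\otimes J^m/J^{m+1})=H^1(\tilde T,J^m/J^{m+1})^r=0$ for $m\ge n$. The theorem on formal functions gives $H^1(\tilde T,F\otimes J^n)=0$. So the basis of $F|_{D_n}$ lifts to sections of $F$. They form a basis along the closed fibre and hence, $f$ being proper, everywhere.
\end{proof}

A {\em stratification} on a vector bundle is a compatible system of isomorphisms between its two pullbacks to the infinitesimal neighbourhoods of the diagonal, satisfying the cocycle condition (\cite{BO}, \S\,2). For schemes the next result is a form of proper descent for crystals, cf.\ \cite{GR}. We give a direct proof which also covers rigid spaces. All auxiliary spaces in it are of the same kind as $X$.

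\begin{prop}\label{descent}
Let $X$ be a space. Suppose that for every $f:Y\to X$ with $Y$ smooth we are given a vector bundle $E_Y$ with integrable connection, and for every $X$-morphism $g:Y'\to Y$ a horizontal isomorphism $g^*E_Y\cong E_{Y'}$, compatibly with composition. Then there is a stratified vector bundle $E$ on $X$ with compatible isomorphisms $f^*E\cong E_Y$.
\end{prop}

\begin{proof}
Let $\Th$ be the category of spaces $T$ equipped with a morphism $T_\red\to X$, and let $\Th_0$ be the full subcategory where $T_\red$ is smooth. An object $T$ of $\Th_0$ locally retracts onto $Y=T_\red$. Taylor's formula for the integrable connection identifies the pullbacks of $E_Y$ along any two maps to $Y$ which agree on the reduced subspace, and these identifications are transitive. We obtain bundles $E_T$ for $T$ in $\Th_0$, compatible with pullback.

For $T$ in $\Th$, a {\em solution} on $T$ is a vector bundle $F$ together with isomorphisms $g^*F\cong E_{T'}$ for all $g:T'\to T$ with $T'$ in $\Th_0$, compatible with composition. Solutions can be pulled back. We show that every $T$ has a solution, unique up to unique isomorphism.

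Artinian local objects lie in $\Th_0$, and a morphism of vector bundles is determined by its restrictions to Artinian local subspaces. Hence there is at most one isomorphism between two solutions, and all compatibilities can be tested on Artinian local $T'$. In particular the problem is local, and we may assume that $T$ is quasi-compact.

We use induction on $\dim T$ and, for fixed dimension, on the number of blow-ups needed to resolve $T_\red$. If this number is zero, $E_T$ is the unique solution. Otherwise let $I\subset\Oh_T$ be the ideal of the first centre, and use the notation of Lemma \ref{glue}. Then $\tilde T_\red$ is the blow-up of $T_\red$ in that centre, and $\dim Z_n<\dim T$. So the induction hypothesis applies to $\tilde T$ and to all $Z_n$. Note that every Artinian local $T'\to T$ factors over $\tilde T$ or over some $Z_n$.

We first run this induction for uniqueness. Two solutions on $T$ are isomorphic on $\tilde T$ and on all $Z_n$, and these isomorphisms necessarily agree on $D_n$. By Lemma \ref{glue} they come from an isomorphism on $T$. Testing on Artinian objects shows that it is an isomorphism of solutions. Thus uniqueness holds for all objects of $\Th$.

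Now we run the induction for existence. By uniqueness the solutions on $\tilde T$ and on the $Z_n$ are compatibly isomorphic on the $D_n$. So they come from a vector bundle $F$ on $T$. Let $g:T'\to T$ be given, with $T'$ in $\Th_0$ quasi-compact. Form $\tilde T'$, $Z'_n$ and $D'_n$ for the ideal $I\Oh_{T'}$. Then $\tilde T'$ maps to $\tilde T$, and $Z'_n$ maps to $Z_n$. Hence both $g^*F$ and $E_{T'}$ pull back to solutions on $\tilde T'$ and on $Z'_n$. Uniqueness and Lemma \ref{glue} give an isomorphism $g^*F\cong E_{T'}$. Testing on Artinian objects shows that these isomorphisms are compatible with composition. So $F$ is a solution.

Let $E$ be the solution on $X$. Its two pullbacks to an infinitesimal neighbourhood of the diagonal are solutions. The unique isomorphisms between them form a stratification.
\end{proof}

\begin{theorem}\label{sing}
Let $X$ be a connected space and $\rho:\pi\to\GL_r(C)$ a continuous representation with topologically finitely generated image. If $\rho$ has no Higgs field, it is associated with a stratified vector bundle on $X$.
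\end{theorem}

\begin{proof}
We may assume that $H=\rho(\pi)$ lies in $\GL_r(\eo)$. Let $\Lambda$ be the local system and $X_H\to X$ the $H$-torsor defined by $\rho$. Choose a lifting $H\to\GL_r(B)$ as in Lemma \ref{lift}. Continuous functions $H\to B$ define sections of $\B$ on $X_H\times H$. So the lifting is a descent datum on $\B^r$ for $X_H\to X$. It defines a locally free $\B$-module $\M$ on $X_v$ with $\M/t\M=V_\rho$.

For every smooth rigid space $Y$ over $X$, Lemma \ref{pull} gives a vector bundle $E_Y=\nu_*(V_\rho|_Y)$ with $(E_Y)_v=V_\rho|_Y$. By Proposition \ref{conn}, $\M$ equips the $E_Y$ with compatible integrable connections.

If $X$ is a scheme, these data are algebraic on smooth varieties $Y$ over $X$. Indeed, suppose first that $\Lambda_4$ is constant on $Y$. By Proposition \ref{closed} ii) the $H$-torsor extends to a normal crossings compactification $\oY$, without Higgs field. So $E_Y$ and its connection extend to $\oY$, where they are algebraic by GAGA. Every morphism of smooth varieties extends to suitable compactifications. Hence the algebraic structure on $Y$ is independent of $\oY$ and compatible with pullback. For general $Y$ we descend it along the pullback of a finite Galois covering of $X$ which trivializes $\Lambda_4$.

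In both cases Proposition \ref{descent} gives a stratified bundle $E$ on $X$ with isomorphisms $E_v|_Y\cong V_\rho|_Y$, compatible in $Y$. Apply this to a resolution $Y_0$ of $X_\red$ and to a resolution of $(Y_0\times_XY_0)_\red$. These are $v$-coverings of $X$ and of $Y_0\times_XY_0$. So the isomorphism on $Y_0$ descends to $X_v$.
\end{proof}

\noindent{\bf Remark} The image of $\rho$ is always topologically finitely generated if $X$ is a scheme or a proper rigid space. It has an open pro-$p$ subgroup $H_1$, and $\Hom_c(H_1,\F_p)$ embeds into the finite group $H^1(X'_\et,\F_p)$ for a finite \'etale covering $X'$ of $X$.

\medskip
\noindent{\bf Example} The theorem fails for $v$-bundles which do not come from representations. Let $X$ be the projective cone over a smooth plane quartic $Q$, and let $f:Y\to X$ be the blow-up of the vertex, with exceptional curve $D$. Then $R^1f_*\Oh=H^1(Q,\Oh)\oplus H^1(Q,\Oh(1))$, and the second summand is non-zero. For large $n$ a non-zero element of it lifts to the class of an extension
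\[
0\longrightarrow f^*\Oh(n)\longrightarrow F\longrightarrow\Oh\longrightarrow0\;.
\]
It splits on $D$, but not over any neighbourhood of the vertex. As $Y\times_XY$ is the union of the diagonal and $D\times D$, a trivialization of $F|_D$ descends $F_v$ to a $v$-bundle on $X$ without Higgs field. If this were analytic, then $F$ and the surjection $F\to\Oh$ would be pulled back from $X$, and the extension would split near the vertex.

\section{Smooth representations and their limits}

From now on $K$ is a finite extension of $\Q_p$, and $X_K$ is a separated scheme of finite type or a proper rigid space over $K$. We assume that $X=X_K\otimes_KC$ is connected and fix $x\in X_K(K)$. Then $\pi_1(X_K,x)=\pi\rtimes G_K$. An element $\sigma\in G_K$ acts on representations by ${}^\sigma\!\rho=\sigma\circ\rho\circ\sigma_*^{-1}$, where the first $\sigma$ is applied to the matrix entries.

\begin{defn}
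A continuous representation $\rho:\pi\to\GL_r(C)$ is smooth if it is fixed by an open subgroup of $G_K$. We write $Ch_r(\pi)$ for the closure of the set of smooth representations in $\Hom_c(\pi,\GL_r(C))$.
\end{defn}

These notions do not change if $K$ is enlarged. The set $Ch_r(\pi)$ is stable under conjugation by $\GL_r(\oK)$, hence by $\GL_r(C)$. For $r=1$ it is the group in (\ref{eq:1}). For projective curves, compare the next result with \cite{DK}.

\begin{prop}\label{smooth}
A smooth representation has no Higgs field.
\end{prop}

\begin{proof}
Every free $\eo$-lattice in $C^r$ has a basis in $\oK^r$. So we may assume that $\rho$ has values in $\GL_r(\eo)$ and is fixed by $G_K$. Then $\eo^r$ is a continuous semilinear representation of $\pi\rtimes G_K$, and the local system $\Lambda$ of $\rho$ is $G_K$-equivariant. For a $\oK$-point $y$, the fibre $\Lambda_y$ is a semilinear representation of an open subgroup of $G_K$. Call $y$ {\em good} if $\Lambda_y[1/p]$, or equivalently $\Lambda_y$, has a basis fixed by an open subgroup. The point $x$ is good.

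Let $Y\to X$ be a resolution of an irreducible component. We claim that if $Y$ has a good point $y$, then the Higgs field vanishes on $Y$ and all $\oK$-points of $Y$ are good. This implies the proposition, since $X$ is connected and two components which meet have a common $\oK$-point.

Enlarge $K$ so that $Y$ and $y$ are defined over $K$ and $\Lambda_y$ has a basis fixed by $G_K$. By \cite{Ta}, Theorem 2, the groups $H^0(G_K,C(-1))$ and $H^1(G_K,C(-1))$ vanish. So the coboundary map from $C(-1)$ to the Banach space of continuous cocycles is bijective, and it has a bounded inverse. Hence there is an integer $c\ge4$ such that, with $\kappa$ the cyclotomic character,
\begin{equation}\label{eq:3}
|\sigma(a)-\kappa(\sigma)a|\le|p|^c|a|\ \mbox{ for all }\sigma\in G_K\quad\Longrightarrow\quad a=0\;.
\end{equation}

Let $N$ be the kernel of the action of $\pi_1(Y,y)$ on $\Lambda_y/p^c$. The subgroup $N\rtimes G_K$ defines a geometrically connected finite \'etale covering $Y'_K\to Y_K$ with a rational point $y'$ over $y$. On it $\Lambda_c$ is equivariantly constant. For every $w\in Y'_K(K)$, the module $\End(\Lambda_w)$ therefore has a basis which is $G_K$-invariant modulo $p^c$. By (H1), the Higgs field at $w$ is an invariant element of $\End(\Lambda_w)\otimes\Omega^1_w(-1)$, and $\Omega^1_w$ has an invariant basis. Applying (\ref{eq:3}) to a coordinate of maximal absolute value shows that this element is zero. Now $y'$ has a neighbourhood in $Y'_K$ which is a polydisc, and the $K$-points of a polydisc are Zariski dense in it. So the Higgs field vanishes on $Y'$ and on $Y$.

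If $X$ is a scheme, let $\oY'$ be a normal crossings compactification of $Y'$ defined over $K$. Otherwise put $\oY'=Y'$. By Proposition \ref{closed} ii), $\Lambda$ extends equivariantly to $\oY'$, and $V(\Lambda)=E_v$ for a vector bundle $E$ on $\oY'$. It carries a semilinear action of $G_K$, which is continuous because $\pi_1(\oY'_K,y')$ acts continuously on $\Lambda_{y'}$.

Sen's theory attaches to a free $R\hat\otimes_KC$-module with continuous semilinear Galois action, $R$ being an affinoid $K$-algebra, a linear endomorphism. It is functorial and compatible with change of $R$ and with finite extension of $K$ (\cite{Se2}; \cite{BC}, \S\S\,3, 4). For $R=K$ it vanishes if and only if there is an invariant basis \cite{Se1}. We obtain an endomorphism $\phi$ of $E$ which vanishes at a $\oK$-point if and only if that point is good. By Proposition \ref{proper} i), $\phi$ lies in $\End(\Lambda)[1/p]$. It vanishes at $y'$, so it is zero. This proves the claim.
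\end{proof}

For the converse we move vector bundles in families defined over $\oK$. In the rigid case we adapt the spreading out argument of Conrad and Gabber, see \cite{BMS}, \S\,13.

\begin{lemma}\label{spread}
Let $X_K$ be a proper rigid space and $E$ a vector bundle on $X$. After a finite extension of $K$ there are a rigid space $S$ over $K$, a vector bundle $\Eh$ on $X_K\times S$ and a point $s\in S(C)$ with $\Eh_s\cong E$.
\end{lemma}

\begin{proof}
Choose a flat formal model $\eX$ of $X_K$. It is proper. By flattening (\cite{BL}, Theorem 4.1), $E$ extends to a vector bundle $F$ on an admissible blow-up of $\eX_\eo$. Since $\eo_n$ is the union of the rings $\eo_L/p^n$ with $L/K$ finite, the centre of the blow-up is defined over a finite extension. So we may assume that $F$ lives on $\eX_\eo$, and that its special fibre comes from a bundle $F_0$ over the residue field $\F$ of $K$.

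As $H^1(\eX_\F,\End F_0)$ is finite, $F_0$ has a versal deformation over a complete noetherian local $\eo_K$-algebra $\Rh$. Let $\eo'_n\subset\eo_n$ be the preimage of $\F$ under the residue map. By Milnor patching, $F/p^n$ and $F_0$ define compatible deformations of $F_0$ over the rings $\eo'_n$. Each $\eo_n'$ is a filtered union of finite local $\eo_K$-algebras with residue field $\F$. Hence versality gives, by induction on $n$, compatible maps $\Rh\to\eo'_n$ and compatible identifications of the induced deformations with the given ones. Their limit $\Rh\to\eo$ is a $C$-point $s$ of the generic fibre $S$ of $\mathrm{Spf}\,\Rh$. We take for $\Eh$ the generic fibre of the versal deformation.
\end{proof}

\begin{prop}\label{approx}
A representation without Higgs field lies in $Ch_r(\pi)$.
\end{prop}

\begin{proof}
We may assume that $\rho$ has values in $\GL_r(\eo)$. Let $\Lambda$ be its local system and fix $n\ge2$. We construct a smooth $\rho'$ with $\rho'\equiv\rho\bmod p^{n-1}$, enlarging $K$ whenever necessary.

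Suppose first that $X$ is a scheme. Choose a proper hypercovering $Y_\bullet\to X$ by smooth varieties with a simplicial normal crossings compactification $\oY_\bullet$, such that $Y_0\to X$ factors over a covering which trivializes $\Lambda_4$ (\cite{De}, 6.2 and 8.3). We use only the terms of degree at most $2$ and take them to be defined over $K$. By Proposition \ref{closed} ii), the pullbacks of $\Lambda$ extend to the $\oY_i$. This gives
\begin{itemize}
\item a vector bundle $E$ on $\oY_0$ with the lattice $E^+=V^+(\Lambda)$ in $E_v$,
\item an isomorphism $\varphi:d_0^*E\silo d_1^*E$ on $\oY_1$ which respects the lattices and satisfies the cocycle condition on $\oY_2$.
\end{itemize}
By GAGA the pair $(E,\varphi)$ is defined over a finitely generated $K$-subalgebra of $C$. So it is the fibre at some $s\in S(C)$ of a family of such pairs, parametrized by a $K$-variety $S$.

If $X$ is a proper rigid space, we put $Y_i=\oY_i=X$ and $\varphi=\mathrm{id}$. We take $E$ from Theorem \ref{sing} and the family from Lemma \ref{spread}. The rest of the argument is the same in both cases.

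Write $(E',\varphi')$ for the fibre at a variable point $s'\in S(C)$. Cover $\oY_0$ by finitely many affinoids $U_a$ on which $E$ is free. Lifting bases, we get isomorphisms $\tau_a:E|_{U_a}\to E'|_{U_a}$ for $s'$ near $s$. They depend analytically on $s'$ and are the identity for $s'=s$. Consider the automorphisms
\[
\tau_b^{-1}\tau_a\ \mbox{ on }U_a\cap U_b\;,\qquad
\varphi^{-1}\,(d_1^*\tau_b)^{-1}\,\varphi'\,(d_0^*\tau_a)\ \mbox{ on }d_0^{-1}U_a\cap d_1^{-1}U_b\;.
\]
These open sets are quasi-compact, so the automorphisms tend uniformly to $1$ as $s'\to s$. For $s'$ close to $s$ they lie in $1+p^n\End(E^+)$, respectively $1+p^n\End(d_0^*E^+)$. As $S(\oK)$ is dense in $S(C)$, we can choose such an $s'$ in $S(\oK)$.

The lattices $\tau_a(E^+)$ now glue to a lattice $E'^+$ respected by $\varphi'$. The $\tau_a$ glue to an isomorphism $E^+/p^n\cong E'^+/p^n$ which carries $\varphi$ to $\varphi'$. By Proposition \ref{proper}, $(E'^+,\varphi')$ comes from a local system on $\oY_0$ with a descent datum, and both are congruent to those of $\Lambda$ modulo $p^{n-1}$. Restrict them to $Y_\bullet$. Modulo any $p^m$ they are defined over a finite subring of $\eo_m$, and finite \'etale coverings descend along proper surjections of schemes (SGA 1, IX 4.12). We obtain a local system $\Lambda'$ on $X$ with $\Lambda'_{n-1}\cong\Lambda_{n-1}$.

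Choose $y\in Y_0(\oK)$ over $x$. Then $\Lambda'_x[1/p]=E'_y$ has a $\oK$-structure. So $\Lambda'_x$ has a $\oK$-rational basis $e'$ which corresponds to the standard basis of $\Lambda_x$ modulo $p^{n-1}$. Let $\rho'$ be the representation of $\Lambda'$ in this basis. Then $\rho'\equiv\rho\bmod p^{n-1}$.

The data $E',\varphi',y,e'$ are defined over a finite extension $L$ of $K$. Let $\sigma\in G_L$. By Proposition \ref{proper} i), a multiple of the canonical isomorphism ${}^\sigma\!E'\cong E'$ by some power of $p$ comes from a morphism of local systems on $\oY_0$. It is compatible with the descent data. So it descends to a morphism ${}^\sigma\!\Lambda'\to\Lambda'$, which is a non-zero scalar with respect to the basis $e'$. Hence ${}^\sigma\!\rho'=\rho'$.
\end{proof}

\begin{theorem}\label{main}
Let $X_K$ be a geometrically connected separated scheme of finite type, or a geometrically connected proper rigid space, over $K$, and let $x\in X_K(K)$. For a continuous representation $\rho:\pi_1(X,x)\to\GL_r(\C_p)$ the following are equivalent.\\
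(a) $\rho$ lies in $Ch_r(\pi_1(X,x))$.\\
(b) $\rho$ is associated with a vector bundle on $X$.\\
(c) $\rho$ is associated with a stratified vector bundle on $X$.\\
(d) $\rho$ has no Higgs field.
\end{theorem}

\begin{proof}
Propositions \ref{smooth} and \ref{closed} i) show that (a) implies (d). The converse is Proposition \ref{approx}. By Theorem \ref{sing} and the remark following it, (d) implies (c). Clearly (c) implies (b), and (b) implies (d) by (H2).
\end{proof}

On an open variety a bundle does not determine its representation. For example, all characters of finite order on $\mathbb{G}_m$ are associated with $\Oh$. Now let $X$ be proper, and let $\Bh_r(X)$ be the set of isomorphism classes of pairs $(E,e)$ with $E$ in $\eB_X$ of rank $r$ and $e$ a basis of $E_x$. By Proposition \ref{proper} i) there is a unique $\rho=\alpha(E,e)$ admitting an isomorphism $E_v\cong V_\rho$ which carries $e$ to the standard basis.

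\begin{cor}\label{bij}
For proper $X$ we have a $G_K$-equivariant surjection
\[
\alpha:\Bh_r(X)\longrightarrow Ch_r(\pi)\;.
\]
Two pairs have the same image if and only if they become isomorphic on $X^\sn$. If $X$ is seminormal, then $\alpha$ is bijective, and every bundle in $\eB_X$ admits an integrable connection.
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with the full faithfulness of $E\mapsto E_v$ on $X^\sn$.
\end{proof}

\section{Line bundles on proper schemes}

Let $X_K$ be a proper, geometrically connected scheme. By Chevalley's theorem, $\Pic^0_X$ is an extension of an abelian variety $A$ by a group $W\times T$ with $W\cong\mathbb{G}_a^u$ and $T\cong\mathbb{G}_m^d$. Following \cite{He2}, let $\Ptt(X)$ be the subgroup of the Lie group $\Pic^\tau(X)=\Pic^\tau_X(C)$ consisting of all $L$ with $L^{n!}\to1$. By (\ref{eq:2}) we have a linear map
\[
\vartheta:H^1(X,\Oh)\longrightarrow H^1(X_v,\Oh)=H^1(X_\et,\Q_p)\otimes C=\Hom_c(\pi,C)\;.
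\]
For smooth $X$ it is the first map in the Hodge--Tate sequence.

The group $\pi^{\mathrm{ab}}$ is the product of a finite group and some $\hat\Z^b$. By \cite{DW1}, Lemma 11, we have $\Hom_c(\hat\Z^b,C^*)=(\eo^*)^b$, and $\log:\Hom_c(\pi,C^*)\to\Hom_c(\pi,C)$ is a surjective local isomorphism of Lie groups whose kernel is the torsion subgroup. We normalize signs so that the character of a $\mu_m$-torsor is associated with the line bundle obtained from the torsor by pushout.

\begin{theorem}\label{lines}
i) We have $\Bh_1(X)=\Ptt(X)$ and $\Pic^\tau(X)/\Ptt(X)\cong\Q^d$.\\
ii) The homomorphism $\alpha:\Ptt(X)\to\Hom_c(\pi,C^*)$ is locally analytic with Lie algebra map $\vartheta$. On torsion subgroups it is the inverse of the Kummer isomorphism.\\
iii) It induces an isomorphism of topological groups
\[
\Ptt(X)/W(C)\silo Ch_1(\pi)\;.
\]
\end{theorem}

\begin{proof}
Since $H^0(X,\Oh)^*$ is divisible, $H^1(X_\et,\mu_m)$ is the $m$-torsion of $\Pic(X)$. Hence $\Bh_1(X)$ contains the torsion subgroup, and there $\alpha$ is the inverse of the Kummer isomorphism.

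Represent a basis $(h_j)$ of $H^1(X,\Oh)$ by \v{C}ech cocycles on a finite affinoid covering. We have $H^1(X_v,\Oh)=H^1(X_v,\Oh^+)[1/p]$. So after multiplication by a power of $p$, these cocycles and the homomorphisms $\vartheta(h_j)$ define the same classes in $H^1(X_v,p^2\Oh^+)$. Applying $\exp:p^2\Oh^+\to\Oh^*$, we get
\[
\alpha(\exp h)=\exp\vartheta(h)\qquad\mbox{for }h\in\textstyle\sum\eo h_j\;.
\]
The line bundles $\exp h$ form an open subgroup $N$ of $\Pic^0_X(C)$, and $\Ptt(X)$ consists of the $L$ with $L^m\in N$ for some $m\ge1$.

If $L^m=\exp h$, choose a character $\psi$ with $\psi^m=\exp\vartheta(h)$. Then $L_v\otimes V_\psi^{-1}$ has order dividing $m$. By the Kummer sequence on $X_v$ it comes from a $\mu_m$-torsor, and such a torsor is finite \'etale. Thus $\Ptt(X)\subset\Bh_1(X)$, and ii) follows. Since $\Pic^0_X(C)$ is divisible, $\log:\Ptt(X)\to H^1(X,\Oh)$ is surjective. As $\log\circ\,\alpha=\vartheta\circ\log$, we see that $\alpha$ maps $\Ptt(X)$ continuously and openly onto $\log^{-1}(\mathrm{im}\,\vartheta)$.

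By Corollary \ref{bij}, the kernel of $\alpha$ on $\Bh_1(X)$ is the kernel of $\Pic(X)\to\Pic(X^\sn)$. It consists of numerically trivial bundles, so it is an algebraic subgroup of $\Pic^\tau_X$. Being torsion-free, it is a vector group and lies in $W$. Conversely $\Pic(X^\sn\times\mathbb{A}^1)=\Pic(X^\sn)$ by \cite{Tr}, so $W$ becomes trivial on $X^\sn$. Hence the kernel is $W(C)$, which is contained in $\Ptt(X)$.

The group $\Pic^\tau(X)$ is generated by the divisible group $\Pic^0_X(C)$ and by torsion elements. Therefore $\Pic^\tau(X)/\Ptt(X)$ is a $\Q$-vector space. It contains $T(C)/(T(C)\cap\Ptt(X))=(C^*/\eo^*)^d=\Q^d$. The quotient of $A(C)$ by any open subgroup is torsion (\cite{Co}, Theorem 4.1; see also \cite{He2}). So this copy of $\Q^d$ is the whole space. In particular $\Pic(X)/\Ptt(X)$ is countable.

Since $\log$ has discrete kernel, a character is smooth if and only if its logarithm has open stabilizer. The elements of $\Hom_c(\pi,C)$ with open stabilizer form a $\oK$-subspace, whose closure $H_0$ is a $C$-subspace. Thus $Ch_1(\pi)=\log^{-1}(H_0)$, and Corollary \ref{bij} gives
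\[
\Bh_1(X)/\Ptt(X)\cong H_0/\mathrm{im}\,\vartheta\;.
\]
The left side is countable and the right side is a $C$-vector space. So both vanish, which proves i) and iii).
\end{proof}

\begin{cor}
The map $\alpha$ is an isomorphism of the whole group $\Pic^\tau(X)$ onto $Ch_1(\pi)$ if and only if $\Pic^0_X$ is an abelian variety. This holds for every normal proper $X$. If $X$ is smooth and its $H^1$ has good reduction, $\alpha$ is the map (\ref{eq:1}).
\end{cor}

\begin{proof}
Only the last assertion remains to be shown. Both $\alpha$ and $\alpha^\tau$ invert the Kummer isomorphism on torsion. Their quotient therefore factors over a continuous equivariant homomorphism $H^1(X,\Oh)\to\Hom_c(\pi,C^*)$. For $L/K$ finite, it maps the divisible group $H^1(X_L,\Oh)$ into the group of $G_L$-invariant characters. By Theorem \ref{lines} the latter is isomorphic to the profinite group $\Pic^\tau_{X_K}(L)$. So the homomorphism is trivial on every $H^1(X_L,\Oh)$, and by density it is trivial.
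\end{proof}

\end{document}
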